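\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ssupp}{SS}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{Automorphic Sheaves on Families of Real Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
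We prove that the category of sheaves with nilpotent singular support on the stack of real $G$-bundles is locally constant over the moduli of real curves, for every connected real reductive group $G$. In particular, this category depends only on the underlying surface with involution, as predicted by the real Betti Langlands conjecture of Ben-Zvi and Nadler. The proof wraps sheaves along a Hitchin flow and controls their dependence on the curve by an estimate for logarithmic derivatives.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected reductive algebraic group over $\R$ and let $k$ be a commutative ring of finite global dimension. A \emph{real curve} is a compact connected Riemann surface with an antiholomorphic involution $\alpha$. A \emph{real $G$-bundle} is a holomorphic $G(\mathbb{C})$-bundle with a lift of $\alpha$ to an antiholomorphic involution, compatible with conjugation on $G(\mathbb{C})$. Given a smooth family of real curves $X\to S$ over a manifold, let $Y\to S$ be the stack of real $G$-bundles on the fibers. Thus $Y_s$ is the stack of real points of $\mathrm{Bun}_G(X_s)$.

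The real nilpotent Higgs fields form a closed conic subset $N_s\subset T^*Y_s$. The universal nilpotent cone of Nadler and Yun \cite{NY21,NY26} lifts these subsets to a closed conic subset $\Lambda\subset T^*Y$. We consider the categories of sheaves of $k$-modules
\[\cC(S)=\Sh_\Lambda(Y),\qquad \cC_s=\Sh_{N_s}(Y_s).\]
Our main result is that they form a local system of categories.

\begin{theorem}\label{main}
If $S$ is contractible, then restriction $\cC(S)\to\cC_s$ is an equivalence for every $s\in S$.
\end{theorem}

There is no condition on the genus, on the real points of the curve or on the real form $G$. The real Betti Langlands conjecture \cite{BN18} proposes a description of $\cC_s$ in terms of local systems on the quotient $X_s/\alpha$. It therefore predicts the following consequence of the theorem.

\begin{corollary}\label{topological}
Up to equivalence, $\cC_s$ depends only on $G$ and on the topological type of $(X_s,\alpha)$. In genus at least $2$, it carries an action of the group of mapping classes commuting with $\alpha$.
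\end{corollary}

For complex curves, the analogue of Theorem \ref{main} was conjectured in \cite[Conjecture 4.4.3]{NY21} and proved by F\ae rgeman and Kj\ae rsgaard \cite{FK26}. Their proof uses the perverse $t$-structure and the non-vanishing of Whittaker coefficients \cite{FR22}, and neither is available on the real analytic stack $Y_s$. Kj\ae rsgaard \cite{Kja26} showed that the completed sum of the universal nilpotent cone with itself is non-characteristic in semisimple rank $1$, which controls $\sHom$-sheaves locally on $\mathrm{Bun}_G$. He also showed that this geometric property fails for $\mathrm{GL}_3$. On the real side, Chen \cite{Che26} studies the twistor line, which has no moduli. As far as we know, Theorem \ref{main} and Corollary \ref{topological} were open already for $\mathrm{SL}_2(\R)$ in genus $2$.

We treat neither the spectral side of the conjecture nor singular curves.

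\begin{question}
Does $\cC_s$ satisfy a gluing formula, in the sense of \cite{NY21}, when a real curve degenerates to a nodal one?
\end{question}

\subsection{The abelian case}
The main estimate can be seen for line bundles. A cotangent vector to $Y$ then has two parts: a holomorphic $1$-form $\phi$, and a quadratic differential $\omega$ which pairs with deformations of the curve. The second part depends on a choice of gauge, and a gauge transformation $g$ changes it by $\phi\cdot\partial\log g$. The size of $g$ plays no role, since the logarithmic derivative kills constants.

Now move the line bundle for time $t$ along a straight line in the Jacobian. To return to a fixed compact set of $\bar\partial$-operators we need a gauge transformation with $\partial\log g=O(1+t)$. Hence $\omega$ changes by $O((1+t)|\phi|)$, and the change disappears in any limit in which $(1+t)\phi\to0$.

\subsection{Collapsing sequences}
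For general $G$, the straight lines are replaced by the Hamiltonian flow of a homogeneous norm $r$ on the Hitchin base. We consider sequences of trajectories of duration $t_n$ whose initial covectors have size $o(1/(1+t_n))$. Since $Y$ is not separated, their endpoints may have non-zero limits. The Higgs field of such a limit is clearly nilpotent. Proposition \ref{key} says that its component along $S$ is also the one prescribed by $\Lambda$.

We use the absolute Higgs fields of \cite{Kja26}, and two observations from that paper: a pair of flags can be split simultaneously, and the logarithmic derivative of an isomorphism of line bundles stays bounded when the isomorphism degenerates. Lemma \ref{gradient} is a quantitative version of the latter.

\subsection{Idea of the proof}
As in \cite{FK26}, we look for generators whose $\Hom$ into any object of $\cC(S)$ is locally constant on $S$. We start from a compactly supported sheaf on a chart whose singular support avoids the nilpotent cone. We transport it along the flow of $r$, push it forward to $Y$, and let the time go to infinity. Proposition \ref{key} shows that the result has singular support in $\Lambda$. Computing a projection to $\Sh_\Lambda$ by such a wrapping is an idea of Ganatra--Pardon--Shende \cite{GPS24} and Kuo \cite{Kuo23}.

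This extends each generator of $\cC_s$ to a neighborhood of $s$, which depends on the generator. Over $\R$ one must also exclude that a piece of the nilpotent cone shrinks away as the curve moves. We deal with both points by deforming a given nilpotent Higgs field over all of $S$, and gluing the objects which corepresent microstalks along this deformation.

\section{Absolute Higgs Fields on Real Curves}

In this section we fix a concrete model for $T^*Y$ and list the facts about singular support that we use.

\subsection{Covectors}
Working locally on $S$, we assume that $X=\Sigma\times S$ with $\alpha$ independent of $s$, and write $J_s$ for the complex structures. Let $\Delta\subset\Sigma$ be the union of a closed disc and its image under $\alpha$, the two being disjoint. After an isotopy, $J_s$ is independent of $s$ near $\Delta$. The letters $D,D'$ denote finite $\alpha$-stable subsets of the interior of $\Delta$.

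We may fix the underlying smooth real $G$-bundle $P$, since it is locally constant on $Y$, and we trivialize it over $\Delta$. Choose a faithful representation of $G$ defined over $\R$. Let $V$ be the associated complex vector bundle, and identify $\mathfrak g$ with its dual by the trace form. Forms, connections and gauge transformations are called real if they are invariant under the lift of $\alpha$.

A point $s$ and a real connection $\nabla$ on $P$ define a point of $Y$, by taking the $(0,1)$-part of $\nabla$ for $J_s$. Every smooth chart of $Y$ lifts locally to a family of pairs $(s,\nabla)$.

\begin{definition}
A \emph{covector with poles in $D$} is a quadruple $w=(s,\nabla,\sigma,\phi)$, where $\sigma\in T_s^*S$ and $\phi$ is a real meromorphic Higgs field for $(s,\nabla)$ with at most simple poles in $D$. It pairs with a tangent vector $(\dot s,\dot\nabla)$ by
\begin{equation}\label{pairing}
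\sigma(\dot s)+\operatorname{Im}\int_\Sigma\tr(\phi\wedge\dot\nabla).
\end{equation}
\end{definition}

For a smooth quadratic differential $q$, locally a product $q_1q_2$ of $(1,0)$-forms, define $\kappa(q)\in T_s^*S$ by
\[\kappa(q)(\dot s)=\operatorname{Im}\int_\Sigma q_1\wedge\bigl(-\tfrac i2\,q_2\circ\dot J\bigr).\]
This only involves $q$ on a compact subset of $\Sigma\setminus\Delta$. Two covectors are \emph{equivalent} if they are related by real gauge transformations, which fix $\sigma$, and by the shifts
\begin{equation}\label{shift}
(s,\nabla,\sigma,\phi)\longmapsto\bigl(s,\nabla+a,\sigma-\kappa(\tr(\phi a)),\phi\bigr)
\end{equation}
by real $(1,0)$-forms $a$. Formula \eqref{shift} follows from \eqref{pairing}, because the $(1,0)$-part of $a$ has derivative $-\frac i2a\circ\dot J$ in the direction $\dot s$. The points of $T^*Y$ are the equivalence classes of covectors without poles. Convergence of covectors always means smooth convergence of the quadruples, away from $D$ in the case of $\phi$.

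Let $Y^D$ be the stack of real bundles with a real framing over $D$. Its cotangent vectors are the covectors with poles in $D$. The group $H=G(\mathbb C)^{D/\alpha}$ changes the framing, and its moment map $\mu$ is given by the residues of $\phi$. Let $Y^{\le c}\subset Y$ be the quasi-compact open substack on which all subbundles of $V$ and $V^\vee$ have slope at most $c$. If $D$ is large, then $H^0(\sHom(V_1,V_2)(-D))=0$ for any two such bundles. The preimage $M\subset Y^D$ of $Y^{\le c}$ is then a Hausdorff manifold, submersive over $S$, and $Y^{\le c}=[M/H]$.

\begin{lemma}\label{montel}
Let $U\to Y$ be a smooth chart lifted to pairs $(s,\nabla)$, and let $w_n$ be covectors with poles in $D$ at a convergent sequence of points of $U$. If their residues and their images in $T^*U$ are bounded, then a subsequence converges.
\end{lemma}
\begin{proof}
Put $\|w\|=|\sigma|+\sup|\phi|$, viewing $\phi$ as a section of $\operatorname{End}V\otimes K(D)$. By Montel's theorem it suffices to bound $\|w_n\|$. If it is unbounded, a subsequence of $w_n/\|w_n\|$ converges to a non-zero covector without poles which vanishes on $TU$. This is impossible, as $U\to Y$ is smooth.
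\end{proof}

\subsection{The nilpotent cone}
A connection on $V$ is \emph{compatible} if its $(0,1)$-part is the given holomorphic structure. A \emph{lift} of a Higgs field $\phi$ over an open subset of $\Sigma$ assigns a smooth quadratic differential $\omega_\nabla$ to each locally defined compatible connection, in such a way that
\begin{equation}\label{lift}
\omega_{\nabla+a}=\omega_\nabla-\tr(\phi a)
\end{equation}
and that $\omega_\nabla$ is holomorphic when $\nabla$ is. The pair $(\phi,\omega)$ is an absolute Higgs field in the sense of \cite{Kja26}. For fixed $\nabla$ with curvature $F_\nabla$, lifts correspond to solutions of
\begin{equation}\label{dbar}
\bar\partial\omega_\nabla=-\tr(\phi F_\nabla).
\end{equation}

\begin{lemma}\label{nilplift}
A nilpotent $\phi$ has a unique lift $\nu$ such that $\nu_\nabla=0$ whenever $\nabla$ preserves a local $\phi$-stable complete holomorphic flag in $V$.
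\end{lemma}
\begin{proof}
Such flags exist locally. Two connections preserving the same flag differ by a triangular form $a$, and $\tr(\phi a)=0$, so each flag defines a lift. Two flags have constant relative position on a dense open set. There they are locally split by a common holomorphic frame, whose trivial connection preserves both. Hence the two lifts agree.
\end{proof}

Let $\cN\subset T^*Y$ be the set of all covectors with $\phi$ nilpotent, and let $\Lambda\subset\cN$ be given by $\sigma=\kappa(\nu_\nabla)$. Taking $\nabla$ to preserve a Borel reduction containing $\phi$, one sees that this condition says that the covector kills all deformations of the curve together with the reduced bundle. So $\Lambda$ is the real form of the cone of Nadler and Yun. Their cone is closed and maps properly and bijectively to the relative nilpotent cone \cite{NY21,NY26}. Hence $\Lambda$ is closed and contains no non-zero covector pulled back from $S$. Each $N_s$ is semialgebraic and isotropic \cite{Gin01}.

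\subsection{Singular support}
We work with unbounded complexes, to which the microlocal theory of \cite{KS90} extends by \cite{RS18}. We freely use the estimates of \cite[Section 5.4]{KS90} for proper direct images and for non-characteristic inverse images and tensor products. In particular, restriction sends $\cC(S)$ to $\cC_s$. We also need the following three facts. We write $(t,\tau)$ for coordinates on $T^*\R$.

\begin{enumerate}
\item[(S1)] If $\ssupp(A)\cap\ssupp(F)$ lies in the zero section, then $\ssupp(\sHom(A,F))\subset\ssupp(F)-\ssupp(A)$. If moreover $A$ is cohomologically constructible, then $\sHom(A,F)\simeq\sHom(A,k)\otimes F$ \cite[Proposition 5.4.14]{KS90}.
\item[(S2)] Let $\pi:U\times\R\to U$ be the projection. If $\xi\in\ssupp(\pi_!B)$, there are $(\xi_n,t_n,\tau_n)\in\ssupp(B)$ with $\xi_n\to\xi$ and $\tau_n\to0$. This is due to Tamarkin, see \cite[Theorem 1.16]{GS14}.
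\item[(S3)] Let $f_t$ be a time-dependent Hamiltonian, homogeneous of degree one, on the complement of the zero section in $T^*M$. Suppose its support is compact modulo scaling, locally uniformly in $t$, and let $\Phi_t$ be its flow. Then any sheaf $A$ on $M$ is the restriction to $t=0$ of a sheaf $A_\bullet$ whose singular support, away from the zero section, consists of the points $(\Phi_t(p),t,-f_t(\Phi_t(p)))$ with $0\ne p\in\ssupp(A)$. Locally in $t$, it agrees with $A$ outside a compact subset of $M$ \cite[Section 3]{GKS12}.
\end{enumerate}

\section{Limits of Hitchin Trajectories}

In this section we introduce the flow and prove the main estimate.

\subsection{The flow}
Let $m$ be the rank of $V$. After shrinking $S$, choose finitely many $(0,1)$-forms $\beta_j$ with values in $K^{1-d_j}$, where $1\le d_j\le m$, which depend smoothly on $s$ and are supported away from $\Delta$. We choose them so that integration against them separates the elements of $H^0(X_s,K^d)$ for each $1\le d\le m$. Put
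\[r(s,\phi)=\Bigl(\sum_j\Bigl|\int_\Sigma\beta_j\tr(\phi^{d_j})\Bigr|^{2\,m!/d_j}\Bigr)^{1/(2\,m!)}.\]
We extend $r$ to all real $\mathfrak g$-valued $1$-forms by applying it to their $(1,0)$-part. The function $r$ is gauge invariant, homogeneous of degree one, and smooth where it is positive. In $T^*M$, the set $\cN$ is given by $r=0$ and $\mu=0$.

We call a real $(0,1)$-form $b$ \emph{subordinate} to $\phi$ if it vanishes near $\Delta$ and its value at each point $z$ is a linear combination of gradients of invariant polynomials at $\phi(z)$. Then $b(z)$ commutes with $\phi(z)$ and lies in every Borel subalgebra containing $\phi(z)$. Indeed, this is clear for the regular semisimple elements of a Borel subalgebra, and these are dense.

Where $r>0$, let $b(\phi)$ be the gradient of $r$ in the variable $\phi$ for the pairing \eqref{pairing}. It is subordinate to $\phi$ and homogeneous of degree zero.

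\begin{lemma}\label{flow}
As long as the bundle stays in $Y^{\le c}$, the Hamiltonian flow of $r$ on $\{r>0\}\subset T^*M$ is
\[(s,\nabla,\sigma,\phi)\longmapsto\bigl(s,\ \nabla+t\,b(\phi),\ \sigma-t\,\partial_sr(s,\phi),\ \phi\bigr).\]
\end{lemma}
\begin{proof}
Since $b(\phi)$ commutes with $\phi$, the right side is again a covector. By \eqref{pairing}, the symplectic form on any smooth family of covectors is the canonical one with positions $(s,\nabla)$ and momenta $(\sigma,\phi)$. The formula solves Hamilton's equations, because $r$ depends only on $(s,\phi)$.
\end{proof}

The same formula defines the \emph{Hitchin trajectory} of any point of $T^*Y\setminus\cN$ for all $t\in\R$.

\begin{lemma}\label{flags}
Given $c$ and $D$, there is an integer $d$ with the following property. For every covector with poles in $D$ over $Y^{\le c}$, there is a cover $\pi:C\to X_s$ of degree at most $d$ with at most $d$ branch points, and a complete holomorphic flag in $\pi^*V$ whose graded pieces have degrees in $[-d,d]$. The flag is preserved by $\phi$ and by every form subordinate to $\phi$.
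\end{lemma}
\begin{proof}
The underlying complex marked curves, bundles and Higgs fields are parametrized by a scheme of finite type. At a geometric generic point of this scheme, $\phi$ lies in a Borel subalgebra over a finite extension of the function field of the curve. This gives a cover and a Borel reduction on it. After a finite base change they spread out over an open set, with constant numerical invariants. We conclude by Noetherian induction, using a complete flag in the representation which is stable under the Borel subgroup.
\end{proof}

The flag remains holomorphic along a Hitchin trajectory and its degrees do not change. Hence the slopes of subbundles of $V$ and $V^\vee$ stay bounded, and we obtain the following.

\begin{corollary}\label{bounded}
For each $c_0$ there is a $c$ such that all Hitchin trajectories starting over $Y^{\le c_0}$ stay over $Y^{\le c}$.
\end{corollary}

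\subsection{Logarithmic derivatives}
The covers in Lemma \ref{flags} may degenerate, so we need an estimate which is uniform in the cover. We measure lengths and areas on $C$ by pulling back a conformal metric from $X_s$.

\begin{lemma}\label{gradient}
Let $s$ range over a compact set and let $\pi:C\to X_s$ have degree at most $d$. Then
\[\|du\|_{L^1}\le c_1\|\bar\partial\partial u\|_{L^1}\]
for all smooth real functions $u$ on $C$, with $c_1$ independent of $s$, $\pi$ and $u$.
\end{lemma}
\begin{proof}
Let $\theta$ be the measure $\pi_*|i\partial\bar\partial u|$. Let $U_j(x)$ be the sum of the $j$ largest values of $u$ on $\pi^{-1}(x)$, counted with multiplicity. Away from the branch points, $U_j$ is locally a maximum of functions whose Laplacian is at least $-\theta$, so $i\partial\bar\partial U_j\ge-\theta$. This extends across the branch points because $U_j$ is continuous. Since $i\partial\bar\partial U_j$ has total integral zero, its total variation is at most $2\theta(X_s)$. The Green function of $X_s$ has integrable gradient, so $\|dU_j\|_{L^1}=O(\theta(X_s))$. Finally, the sum of $|du|$ over the sheets equals $\sum_j|dU_j-dU_{j-1}|$ almost everywhere.
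\end{proof}

\subsection{Collapsing sequences}

\begin{definition}
A sequence of covectors $w_n=(s_n,\nabla_n+t_nb_n,\sigma_n,\phi_n)$ with poles in a fixed $D$, where $t_n\ge0$, is \emph{collapsing} if
\begin{enumerate}
\item $(s_n,\nabla_n)$ converges;
\item $b_n$ is subordinate to $\phi_n$ and converges;
\item $\sigma_n\to0$ and $(1+t_n)\phi_n\to0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{key}
Let $w_n$ be collapsing and let $w_n'$ be equivalent to $w_n$. If $w_n'$ converges to a covector $w'$ without poles, then $w'\in\Lambda$.
\end{proposition}
\begin{proof}
Write $w_n'=(s_n,\nabla_n',\sigma_n',\phi_n')$ and $w'=(s,\nabla',\sigma',\phi')$. The eigenvalues of $\phi_n'$ are those of $\phi_n$, so $\phi'$ is nilpotent.

\emph{Reduction to absolute Higgs fields.} Put $\Omega=\Sigma\setminus\Delta$. Since $b_n$ has type $(0,1)$, the curvature of $\nabla_n+t_nb_n$ is $O(1+t_n)$. So the right side of \eqref{dbar} tends to zero near $\overline\Omega$. As $\Omega$ is an open surface, we can solve this equation and get lifts of $\phi_n$ over $\Omega$ whose values $\omega_n$ on $\nabla_n+t_nb_n$ tend to zero uniformly. Transport these lifts to $w_n'$, and let $\omega_n'$ be their values on $\nabla_n'$. By \eqref{shift} and \eqref{lift},
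\[\sigma_n'-\kappa(\omega_n')=\sigma_n-\kappa(\omega_n)\longrightarrow0.\]
It therefore suffices to show that a subsequence of $\omega_n'$ converges to $\nu_{\nabla'}$ locally uniformly on $\Omega$, where $\nu$ is the lift of $\phi'$ from Lemma \ref{nilplift}. By \eqref{dbar}, $\bar\partial\omega_n'$ converges smoothly. By Cauchy's formula it is then enough to prove convergence in $L^1_{\mathrm{loc}}$ away from a finite set.

\emph{Triangular connections.} We drop the index $n$; all constants will be independent of it. Apply Lemma \ref{flags} to $(\nabla,\phi)$ and pull everything back to $C$. Let $L_i$ be the graded pieces of the flag. Let $\lambda_i$ and $b_i$ be the forms by which $\phi$ and $b$ act on them. We have $|\lambda_i|\le|\phi|$ and $|b_i|=O(1)$, where norms are taken in a fixed Hermitian metric $h$ on $V$.

Use the gauge transformation relating $w$ and $w'$ to identify their holomorphic bundles. We obtain a single holomorphic bundle with a flag, two compatible connections $\nabla+tb$ and $\nabla'$, and two metrics $h$ and $h'$, where $h'$ is the pullback of $h$. Let $\eta$ be the strictly lower triangular part of $\nabla$ for the $h$-orthogonal splitting of the flag. Define $\eta'$ in the same way from $\nabla'$ and $h'$. These forms have type $(1,0)$, and
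\[\widetilde\nabla=\nabla+tb-\eta,\qquad\widetilde\nabla'=\nabla'-\eta'\]
are compatible connections preserving the flag.

The Chern connections of $(\nabla^{0,1},h)$ and $(\nabla'^{\,0,1},h')$ have bounded curvature, and differ from $\nabla$ and $\nabla'$ by bounded forms. The steps of the flag have bounded degree. The Chern--Weil formula for subbundles thus shows that $\eta$ and $\eta'$ are bounded in $L^2$, each for its own metric. It also shows that the Chern curvatures $F_i$ of $(L_i,\nabla^{0,1},h)$ and $F_i'$ of $(L_i,\nabla'^{\,0,1},h')$ are bounded in $L^1$.

\emph{Comparison on the graded pieces.} Put $u_i=\log(h'/h)$ on $L_i$. Adding $tb_i$ to the holomorphic structure adds $t(b_i-\bar b_i)$ to the Chern connection of $h$. Hence
\[\bar\partial\partial u_i=F_i'-F_i-t\,d(b_i-\bar b_i).\]
Write $b_i$ as the sum of $\bar\partial e_i$ and a harmonic form. This decomposition is orthogonal, so $de_i$ is bounded in $L^2$, and hence in $L^1$. The function $u_i-t(e_i+\bar e_i)$ has $\bar\partial\partial$ equal to $F_i'-F_i$. Lemma \ref{gradient} now gives
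\[\|\partial u_i\|_{L^1}=O(1+t).\]
The connections induced on $L_i$ by $\widetilde\nabla'$ and $\widetilde\nabla$ differ by $\partial u_i$ plus a form of size $O(1+t)$. Since $\phi$ and $\widetilde\nabla'-\widetilde\nabla$ are triangular, \eqref{lift} gives
\[\omega'+\tr(\phi'\eta')=\omega+\tr(\phi\eta)-\sum_i\lambda_i\bigl(\partial u_i+O(1+t)\bigr).\]
We restore the index. As $\omega_n\to0$ and $(1+t_n)\phi_n\to0$, we conclude that
\begin{equation}\label{small}
\|\omega_n'+\tr(\phi_n'\eta_n')\|_{L^1(\pi_n^{-1}\Omega)}\longrightarrow0.
\end{equation}

\emph{Passing to the limit.} We may assume that the branch points of $\pi_n$ converge. Away from their limits, each local sheet gives a holomorphic flag in the convergent bundles $(V,\nabla_n')$. These flags have bounded total area, since $\eta_n'$ is bounded in $L^2$. After passing to a subsequence, they converge smoothly away from a finite set. The limit flags are $\phi'$-stable, and they are preserved by the limit $\nabla'-\eta'$ of the connections $\nabla_n'-\eta_n'$. Hence $\nu_{\nabla'}=-\tr(\phi'\eta')$, and \eqref{small} is the required convergence.
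\end{proof}

\section{Wrapping Test Sheaves}

In this section we construct objects of $\cC(U)$ for small open subsets $U\subset S$. Choose $c_0$ and $c$ as in Corollary \ref{bounded}. Let $u:M\to Y$ be a framed chart of $Y^{\le c}$, and let $M^\circ\subset M$ be the preimage of $Y^{\le c_0}$. Every point of $Y$ lies in the image of some $M^\circ$.

\begin{definition}
A \emph{test sheaf} at $s_0$ is a cohomologically constructible sheaf $A$ on $M^\circ_{s_0}$ with compact support, whose singular support meets $N_{s_0}$ only in the zero section.
\end{definition}

Trivializing $M\to S$ near the support, we extend $A$ constantly over a neighborhood of $s_0$, and keep the notation $A$. If the neighborhood is small, then $\ssupp(A)$ meets $\cN$ only in the zero section.

\begin{proposition}\label{wrap}
For each test sheaf $A$ there are a neighborhood $U$ of $s_0$, an object $W(A)\in\cC(U)$ and a map $u_!A\to W(A)$ such that
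\[\Hom(W(A),F)\xrightarrow{\ \sim\ }\Hom(A,u^!F)\]
over every open $U'\subset U$, for every sheaf $F$ on $Y_{U'}$ with $\ssupp(F)\subset\cN$.
\end{proposition}

\subsection{The isotopy}
Put $T=(-1,\infty)$.

\begin{lemma}\label{isotopy}
Over a neighborhood $U$ of $s_0$, the sheaf $A$ extends to a sheaf $A_\bullet$ on $M\times T$, with support proper over $U\times T$, such that every non-zero point $(w,t,\tau)\in\ssupp(A_\bullet)$ satisfies the following.
\begin{enumerate}
\item $w\notin\cN$.
\item If $\mu(w)=0$, then $w$ is the image of a point of $\ssupp(A)\cap\mu^{-1}(0)$ under the Hitchin flow at time $t$, and $\tau=-r(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a Euclidean norm on the dual of the Lie algebra of $H$. The Hamiltonian flow of $|\mu|^2$ moves points along $H$-orbits, with a velocity of constant norm in the Lie algebra, so it is complete. It commutes with the flow of the $H$-invariant function $r$.

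Let $\chi$ be a smooth function on $[0,\infty)$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$. Let $\psi:S\to[0,1]$ be a function of small compact support, equal to $1$ on a neighborhood $U$ of $s_0$. For a smooth decreasing function $\varepsilon(t)>0$, put
\[f_t=\psi(s)\,r\,\chi\bigl(|\mu|^2/\varepsilon(t)^2r^2\bigr).\]
This function is smooth outside $\cN$. Its flow preserves $s$, $r$ and $|\mu|$. Up to a translation in $\sigma$, the flow at time $t$ is a flow of $|\mu|^2$ composed with the flow of $r$ for a time of absolute value at most $c_2|t|$, where $c_2$ depends only on $\chi$. A trajectory stops once $\varepsilon(t)r\le|\mu|$.

Let $Z$ be the set of non-zero points of $\ssupp(A)$ over the support of $\psi$. It is compact modulo scaling and disjoint from $\cN$. On $Z\cap\mu^{-1}(0)$ the flow of $r$ exists in $T^*M$ for all time, by Corollary \ref{bounded}. We can therefore choose $\varepsilon(t)$ so small that it exists up to time $\pm c_2(|t|+1)$ on $Z\cap\{|\mu|\le\varepsilon(t)r\}$. The flow of $f_t$ is then defined on $Z$ for all $t\in T$. Multiply $f_t$ by a cutoff equal to $1$ near these trajectories, and apply (S3). Both assertions hold because $r$ and $|\mu|$ are conserved, and $f_t=r$ near $\mu^{-1}(0)\setminus\cN$ over $U$.
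\end{proof}

\subsection{Direct image to the stack}
Put $B=(u\times\mathrm{id})_!A_\bullet$, a sheaf on $Y_U\times T$. The map $u$ is not proper on the support of $A_\bullet$, because $Y$ is not separated. The next lemma bounds the resulting contribution from infinity.

\begin{lemma}\label{infinity}
Let $M'\to Y_U$ be a small smooth chart lifted to pairs $(s,\nabla)$. There is a set $D'$ with the following property. For each $(w',t,\tau)\in\ssupp(B)$ over $M'$, there are equivalent covectors $w_n$ and $w_n'$ with poles in $D'$ such that $w_n'\to w'$, and $w_n$ converges to a covector $w$ without poles with $(w,t,\tau)\in\ssupp(A_\bullet)$. In particular $\tau=-r(w')$.
\end{lemma}
\begin{proof}
Let $I=M\times_YM'$, with projections $p$ and $p'$. A point of $I$ consists of points $y\in M$, $y'\in M'$ and an isomorphism $g$ of the corresponding bundles. By base change, $B$ restricts to $p'_!p^*A_\bullet$ on $M'\times T$.

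Choose $D'$ so large that no non-zero map $V_y\to V_{y'}$ or $V_{y'}\to V_y$ vanishes on $D'$, for any $y$ and $y'$ over the same point of $S$. Using Hermitian metrics on the two families of bundles, put
\[\rho=\log\sum_{x\in D'}\bigl(|g(x)|^2+|g(x)^{-1}|^2\bigr).\]
By Montel's theorem, $(p,p',\rho):I\to M\times M'\times\R$ is proper. Locally on $M\times M'$ we may view $\rho$ as a function of $y$, $y'$ and the element $g|_{D'}$ of $H'=G(\mathbb C)^{D'/\alpha}$. Its derivatives in $y$ and $y'$ are bounded. Its derivative along $H'$ is bounded in both the left and the right trivialization.

Push forward first along $(p',\rho)$, which is proper on the support, and then along $\R$ using (S2). We obtain points $(y_n,y_n',g_n)\in I$, covectors $(\xi_n,t_n,\tau_n)\in\ssupp(A_\bullet)$ at $y_n$, covectors $\xi_n'$ at $y_n'$, and numbers $\delta_n\to0$, such that
\[p^*\xi_n-p'^*\xi_n'=\delta_n\,d\rho,\qquad(\xi_n',t_n,\tau_n)\to(w',t,\tau).\]
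We may assume that $y_n$ converges, and lift $M$ to pairs $(s,\nabla)$ near the limit. There we have $I=(M\times H')\times_{Y^{D'}}M'$, and $M\times H'\to Y^{D'}$ is smooth. So a covector on $M\times H'\times M'$ which vanishes on $TI$ comes from $T^*Y^{D'}$. This gives equivalent covectors $w_n$ at $y_n$ and $w_n'$ at $y_n'$, with poles in $D'$. The residues of both are $O(\delta_n)$. Their images in $T^*M$ and $T^*M'$ differ from $\xi_n$ and $\xi_n'$ by $O(\delta_n)$.

By Lemma \ref{montel} we have $w_n'\to w'$, so $r(w_n)=r(w_n')$ is bounded. If $\xi_n$ were unbounded, the same lemma would give a non-zero limit of $w_n/|\xi_n|$ without poles and with $r=0$. This contradicts Lemma \ref{isotopy}(1). Hence a subsequence of $w_n$ converges to a covector $w$ as required. Finally $\tau=-r(w)=-r(w')$ by Lemma \ref{isotopy}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wrap}]
Let $\pi:Y_U\times T\to Y_U$ be the projection and put $W(A)=\pi_!(B\otimes k_{\{t>0\}})[1]$. There is an exact triangle
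\[\pi_!(B\otimes k_{\{t\ge0\}})\longrightarrow u_!A\longrightarrow W(A).\]

Let $\ssupp(F)\subset\cN$, and let $\mathcal H$ be the direct image to $U'\times T$ of $\sHom(A_\bullet,(u\circ\mathrm{pr}_M)^!F)$. By Lemma \ref{isotopy}(1) we may apply (S1). If the difference of a point of $\cN$ and a point of $\ssupp(A_\bullet)$ is pulled back from $U'\times T$, then the second point lies over $\cN$, and so it is zero. Hence $\tau=0$ on $\ssupp(\mathcal H)$, and $\mathcal H$ is pulled back from $U'$. Its sections with support in $\{t\ge0\}$ therefore vanish. These sections compute $\Hom$ from the first term of the triangle to $F$, which proves the isomorphism.

It remains to show that every $v\in\ssupp(W(A))$ lies in $\Lambda$. We work in a chart $M'$ as above. On $\ssupp(B)$ we have $\tau=-r$, and tensoring with $k_{\{t>0\}}$ only adds non-positive multiples of $dt$ at $t=0$. Apply (S2) in the coordinate $\log(1+t)$, whose dual coordinate is $(1+t)\tau$. We get points $(v_n,t_n,-r(v_n))\in\ssupp(B)$ with
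\[t_n\ge0,\qquad v_n\to v,\qquad(1+t_n)\,r(v_n)\to0.\]
Apply Lemma \ref{infinity} to each $v_n$. Let $w_{n,j}$ and $w_{n,j}'$ be the resulting sequences, and let $z_n=\lim_jw_{n,j}$.

If $z_n$ is a zero covector, then $(w_{n,j})_j$ is collapsing with all times equal to $0$, and $v_n\in\Lambda$ by Proposition \ref{key}. If this happens for infinitely many $n$, we are done because $\Lambda$ is closed.

Otherwise we may assume that $z_n$ is the image at time $t_n$ of a point $(s_n,\nabla_n,\sigma_n,\phi_n)\in\ssupp(A)$ without poles. Since $\ssupp(A)$ is compact modulo scaling over compact subsets of $U$ and avoids $\cN$, we may assume that $(s_n,\nabla_n)$ and $(\sigma_n,\phi_n)/r(v_n)$ converge. By Lemma \ref{flow}, $z_n$ is equivalent to
\[\bigl(s_n,\ \nabla_n+t_nb(\phi_n),\ \sigma_n-t_n\partial_sr(s_n,\phi_n),\ \phi_n\bigr).\]
These quadruples form a collapsing sequence, as $\partial_sr(s_n,\phi_n)=O(r(v_n))$. After replacing the $w_{n,j}$ by equivalent covectors, they converge to the displayed quadruple as $j\to\infty$. Write the connection $\nabla_{n,j}$ of $w_{n,j}$ as
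\[\bigl(\nabla_{n,j}-t_nb(\phi_{n,j})\bigr)+t_nb(\phi_{n,j}).\]
The first term tends to $\nabla_n$ as $j\to\infty$. Hence, if $j(n)$ grows fast enough, $w_{n,j(n)}$ is collapsing and $w'_{n,j(n)}\to v$. Proposition \ref{key} gives $v\in\Lambda$.
\end{proof}

\subsection{Good objects}

\begin{definition}
An object $Q\in\cC(U)$ is \emph{good} if each $Q_s\in\cC_s$ is compact and the following holds for every open $U'\subset U$ and every $F\in\cC(U')$. The direct image of $\sHom(Q,F)$ to $U'$ is locally constant, and restriction identifies its stalk at $s$ with $\Hom(Q_s,F_s)$.
\end{definition}

\begin{corollary}\label{good}
The object $W(A)$ is good, and $W(A)_s$ corepresents the functor $E\mapsto\Hom(A_s,u^!E)$ on $\cC_s$.
\end{corollary}
\begin{proof}
The second claim is Proposition \ref{wrap} for the direct image of $E$ along $Y_s\to Y$, whose singular support lies in $\cN$. By (S1) this functor commutes with colimits, so $W(A)_s$ is compact. Now let $F\in\cC(U')$. By (S1), the sheaf $\sHom(A,u^!F)\simeq\sHom(A,k)\otimes u^!F$ has singular support in $\Lambda-\ssupp(A)$, which contains no non-zero covector pulled back from $S$. Its support is proper over $U'$. So its direct image is locally constant, and proper base change identifies the stalks.
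\end{proof}

\section{Deforming Nilpotent Higgs Fields}

In this section we extend good objects over the whole base and prove the main results. We assume that $S$ is a small open ball.

A nilpotent Higgs field takes its values in a single complex nilpotent orbit $O$ away from finitely many points. We call $O$ its \emph{type}, and write $N_O$ for the set of fields of type $O$ in the relative cotangent stack of $Y\to S$. We order orbits by closure. Every nilpotent field close to a field of type $O$ has type at least $O$.

\begin{lemma}\label{section}
Every point of $N_O$ over $s_1\in S$ extends to a smooth section $\gamma:S\to N_O$ with the following property. There is a non-empty finite set $Z\subset\Sigma$ such that $\gamma(s)$ takes values in $O$ outside $Z$, and its germs at the points of $Z$ are independent of $s$ up to isomorphism.
\end{lemma}
\begin{proof}
Let $(\nabla,\phi)$ represent the point. Let $Z$ be a non-empty finite $\alpha$-stable set outside which $\phi$ takes values in $O$. Choose holomorphic coordinates at the points of $Z$, compatible with $\alpha$ and smooth in $s$. By isotopy extension we may change the trivialization of $X\to S$ so that $J_s$ is independent of $s$ near $Z$.

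Let $\phi_s$ be the $(1,0)$-part of $\phi$ for $J_s$. Since $O$ is stable under scaling, $\phi_s$ takes values in $O$ outside $Z$. Its $\bar\partial$-derivative for $(s,\nabla)$ therefore takes values in the subbundle $[\mathfrak g,\phi_s]$, and it vanishes near $Z$. So we can solve $\bar\partial\phi_s+[a_s,\phi_s]=0$ with a $(0,1)$-form $a_s$ which is smooth in $s$, and zero near $Z$ and for $s=s_1$. Averaging makes $a_s$ real. Put $\gamma(s)=(\nabla+a_s,\phi_s)$.
\end{proof}

Call a point of $N_O$ over $s$ \emph{regular} if, in a framed chart, it is a smooth point of the reduced complex variety of fields of type $O$ on $X_s$, and this variety is Lagrangian there. The next argument is the comparison of local and global deformations used for arc spaces in \cite{BNS16}.

\begin{lemma}\label{smooth}
Suppose $\gamma(s_1)$ is regular. Then, in a framed chart, $N_O$ is a submanifold near each $\gamma(s)$, submersive over $S$ and with Lagrangian fibers.
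\end{lemma}
\begin{proof}
We work over $\mathbb C$. Let $\mathcal B$ be the formal versal deformation space of the marked curve $X_s$, and choose formal coordinates along $\mathcal B$ at the points of $Z$. Let $\mathcal M$ be the formal space of deformations of the curve and of the framed Higgs bundle $\gamma(s)$, the field being required to take values in $\overline O$. Let $\mathcal D$ be the corresponding deformation groupoid for the restriction of $\gamma(s)$ to the formal discs at $Z$.

The map $\mathcal M\to\mathcal B\times\mathcal D$ is formally smooth. Indeed, Higgs bundles with values in $O$ are all locally isomorphic and have smooth automorphism groups. Over an affine scheme they therefore lift across a square-zero extension, uniquely up to isomorphism. We apply this to $X_s\setminus Z$ and to the punctured discs, and glue by \cite{BL95}.

Thus $\mathcal M$ is versal for $\mathcal B\times\mathcal D$. Over $\mathcal B$, it is the product of $\mathcal B$, a miniversal space $\mathcal D_0$ for $\mathcal D$, and a formal polydisc. By Lemma \ref{section}, $\mathcal D_0$ does not depend on $s$. Its reduction is smooth because $\gamma(s_1)$ is regular. So the reduction of $\mathcal M$ is smooth over $\mathcal B$ for every $s$, and its fibers have Lagrangian dimension because $S$ is connected. The claim follows by taking real points and pulling back to $S$.
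\end{proof}

Let $N'$ be the closed set of nilpotent fields whose type is not strictly larger than $O$. It agrees with $N_O$ near every point of $N_O$.

\begin{lemma}\label{microstalk}
Suppose $\gamma(s_1)$ is regular. Every $s_0\in S$ has a neighborhood $U$ with a good object $Q\in\cC(U)$ such that
\[\Hom(Q_s,E)=0\iff\gamma(s)\notin\ssupp(E)\]
for all $s\in U$ and all $E\in\cC_s$ with $\ssupp(E)\subset N'$.
\end{lemma}
\begin{proof}
Lift $\gamma(s_0)$ to a point $(y,\xi)\in T^*M^\circ_{s_0}$. The set $N_{s_0}$ lies in the union of the conormal bundles of a stratification. Hence, by Sard's theorem, the conormal bundle of almost every level set of a smooth function avoids $N_{s_0}$ outside the zero section. In particular, the constant sheaf $A$ on a suitable small open ball around $y$ is a test sheaf. If $O=0$, the sheaves $E$ in question are locally constant, and we take $Q=W(A)$.

Now let $O\ne0$, so that $\xi\ne0$. Choose a function $f$ near $y$ with $f(y)=0$ and $df(y)=\xi$, such that the graph of $df$ is transverse to the Lagrangian $N_{O,s_0}$ at $(y,\xi)$. In the cosphere bundle, both $N_{s_0}$ and the positive conormal of $\{f=0\}$ have less than half the dimension. After a perturbation of $f$ vanishing to third order at $y$, they therefore meet only at $(y,\xi)$.

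Let $\chi\ge0$ be a smooth function of small compact support with $\chi(y)>0$, and put $\Omega_a=\{f<a\chi\}$. For small $\delta>0$, the outward conormals of the $\Omega_a$ with $|a|\le\delta$, taken over the support of $\chi$, cross $N'_{s_0}$ exactly once and transversally. For almost all such $\delta$, those of $\Omega_{\pm\delta}$ avoid all of $N_{s_0}$. Where $\chi>0$ this follows from Sard's theorem applied to $f/\chi$, and where $\chi=0$ from the choice of $f$. So $A=k_{\Omega_\delta\setminus\Omega_{-\delta}}$ is a test sheaf.

By Lemma \ref{smooth}, for $s$ near $s_0$ there is still exactly one crossing with $N'_s$. It is transverse, and it lies on the same connected smooth Lagrangian piece as $\gamma(s)$. By the microlocal Morse lemma, $\Hom(A_s,u^!E)$ is the microstalk of $u^!E$ at this crossing. The microstalk vanishes if and only if $\ssupp(E)$ avoids that piece \cite[Section 7.5]{KS90}. We take $Q=W(A)$ and apply Corollary \ref{good}.
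\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
First let $S$ be a small ball. Over any ball $U\subset S$, the good objects form a thick subcategory of $\cC(U)$, and restriction to a point is fully faithful on it. Let $\cG\subset\cC(S)$ be the category of good objects, $\cG_s\subset\cC_s$ its essential image, and $\cG_s^\perp$ the right orthogonal. We claim that $\cG_s^\perp=0$ for all $s$.

Suppose not. Let $O$ be maximal among the types of points of $\ssupp(E)$, for all $s\in S$ and $E\in\cG_s^\perp$. Then all these singular supports lie in $N'$. Choose $E_1\in\cG_{s_1}^\perp$ whose singular support meets $N_O$. Singular supports are involutive \cite[Theorem 6.5.4]{KS90}, and the non-regular points of $N_{O,s_1}$ form an isotropic set of less than Lagrangian dimension. So $\ssupp(E_1)$ contains a regular point. Extend this point to a section $\gamma$ by Lemma \ref{section}, and cover $S$ by balls $U_i$ with good objects $Q^i$ as in Lemma \ref{microstalk}.

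For $s\in U_i$, let $\cT_s$ be the thick subcategory generated by $\cG_s$ and $Q^i_s$. Its right orthogonal is
\begin{equation}\label{orth}
\cT_s^\perp=\{E\in\cG_s^\perp:\gamma(s)\notin\ssupp(E)\}.
\end{equation}
A thick subcategory of compact objects is determined by its right orthogonal \cite[Lemma 2.2]{Nee92}, so $\cT_s$ does not depend on $i$. Let $\cT(U)$ be the category of good objects over $U$ with fiber in $\cT_s$ for every $s\in U$. These conditions are local, so $\cT$ is a sheaf of $\infty$-categories on $S$. For a ball $U\subset U_i$ and $s\in U$, the functor $\cT(U)\to\cT_s$ is fully faithful. Its image is thick and contains $\cG_s$ and $Q^i_s$, so it is an equivalence.

Hence $\cT$ is locally constant, and $\cT(S)\to\cT_s$ is an equivalence because $S$ is contractible. But $\cT(S)\subset\cG$, so $\cT_s=\cG_s$. Now \eqref{orth} contradicts $\gamma(s_1)\in\ssupp(E_1)$. This proves the claim.

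For $Q\in\cG$ and $F\in\cC(S)$ we have $\Hom(Q,F)=\Hom(Q_s,F_s)$ for every $s$. So $Q$ is compact in $\cC(S)$. If $F$ is right orthogonal to $\cG$, then all $F_s$ vanish by the claim, and $F=0$. Thus $\cC(S)\to\cC_s$ preserves colimits and identifies the compact generators $\cG$ with the compact generators $\cG_s$. It is therefore an equivalence.

For general $S$, we have shown that the sheaf of categories $U\mapsto\cC(U)$ is locally constant with stalks $\cC_s$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{topological}]
Two real curves of the same topological type are given by $\alpha$-invariant Riemannian metrics on one oriented surface with involution. The segment joining the metrics defines a family of real curves over an interval, to which Theorem \ref{main} applies. In genus at least $2$, take for $S$ the fixed locus of $\alpha$ in Teichm\"uller space, which is contractible. The mapping classes commuting with $\alpha$ act on the universal real curve over $S$. Hence they act on $(Y,\Lambda)$ and on $\cC(S)\simeq\cC_s$.
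\end{proof}

\end{document}
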